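\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\gen}[1]{\left\langle{#1}\right\rangle}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\newcommand{\diff}{\operatorname{Diff}^{\mathrm{an}}_\omega(S)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

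\title[Transitivity without genericity]{Transitivity of non-abelian groups of analytic area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every group of real-analytic area-preserving diffeomorphisms of a closed orientable surface is transitive, unless it is virtually abelian or it preserves a finite union of piecewise analytic curves. Outside these two cases, the action is also ergodic if its random Lyapunov exponents are nonzero.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be a closed connected orientable real-analytic surface with an analytic area form $\omega$, and let $\diff$ be the group of real-analytic diffeomorphisms that preserve $\omega$. A subgroup is \emph{transitive} if it has a dense orbit. By a \emph{net} we mean a finite union of piecewise analytic closed curves. Such a curve is the image of a continuous map of the circle which, outside a finite set, is locally a homeomorphism onto a regular analytic arc. We prove the following alternative.

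\begin{theorem}\label{th:main}
Let $\Gamma$ be a subgroup of $\diff$ which is not virtually abelian. Then exactly one of the following holds:
\begin{enumerate}
\item $\Gamma$ and all its subgroups of finite index are transitive;
\item $\Gamma$ preserves a net that disconnects $S$.
\end{enumerate}
If $\Gamma$ has no finite orbit, the net in $(2)$ can be taken to be a finite union of disjoint analytic circles.
\end{theorem}

When $\Gamma=\gen{f,g}$, transitivity of $\Gamma$ is equivalent to transitivity of the iterated function system of $f$ and $g$, that is, to the existence of a dense orbit along some sequence of forward compositions \cite[\S2]{KN}.

Koropecki and Nassiri \cite{KN}, extending Moeckel's theorem on twist maps \cite{moeckel}, proved that a $C^r$ generic pair is transitive. Their proof perturbs one of the maps to remove all common invariant continua, and it does not say which pairs are exceptional. Theorem \ref{th:main} identifies the exceptional pairs in the analytic category. The invariant continua of a single map can be very irregular, but in a group which is not virtually abelian only piecewise analytic curves can obstruct transitivity. The transitivity results we know for prescribed non-abelian groups need additional structure: closeness to a group of rotations \cite{DK,DDZ}, uniform expansion on average \cite{DDZ}, or an algebraic action with parabolic elements \cite{CD,CDM}.

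Both exceptions occur. If $u$ is an analytic function that changes sign, all the flows with Hamiltonians of the form $uH$ preserve $\{u=0\}$. On the abelian side, for suitable Liouville $\alpha$ there is a continuous, nowhere analytic $u$ such that $\varphi(x)=u(x+\alpha)-u(x)$ is analytic. The orbit closures of $(x,y)\mapsto(x+\alpha,y+\varphi(x))$ in $\T^2$ are then the graphs of $u+\text{const}$, so this map is not transitive and preserves no net.

Koropecki and Nassiri also asked about ergodicity. Let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$. The top Lyapunov exponent $\lambda(x)\geq 0$ of random compositions with law $\mu$ is defined for almost every $x$, and it is a $\Gamma$-invariant function.

\begin{theorem}\label{th:ergodic}
Suppose that such a group $\Gamma\subset\diff$ is not virtually abelian and preserves no net that disconnects $S$. Then $\{\lambda>0\}$ is either a null set or a single ergodic component of the area. In particular, $\Gamma$ is ergodic if $\lambda>0$ almost everywhere.
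\end{theorem}

By Ledrappier's theorem \cite{ledrappier}, the last condition can fail only if, over a set of positive area, $\Gamma$ preserves a measurable family of probability measures on the projectivized tangent planes.

Theorem \ref{th:main} also gives an analytic version of the theorem of \cite{KN}, in which one of the two maps is prescribed. Analytic convergence means uniform convergence on a fixed complex neighborhood of $S$.

\begin{corollary}\label{cor:generic}
Let $f\in\diff$ have infinite order. The maps $g\in\diff$ for which $\gen{f,g}$ is transitive form a $G_\delta$ set in the $C^0$ topology, and every element of $\diff$ is an analytic limit of such maps.
\end{corollary}

The main step in the proof of Theorem \ref{th:main} concerns a single map. The terminology is explained in \S\ref{sec:prime}.

\begin{theorem}\label{th:boundary}
Let $g\in\diff$, $g\neq\id$, preserve a residual domain $V$ and fix a prime end in a boundary circle $C$ of $V$. Then $C$ is piecewise analytic. Its image in $S$ is a finite union of arcs, each of which is either pointwise fixed by $g^2$ or a connection between fixed points of $g^2$.
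\end{theorem}

That fixed prime ends force saddle connections is an idea of Mather \cite{mather-area}, building on Cartwright and Littlewood \cite{CL}. His hypotheses on the fixed points were weakened in \cite{KLN} and \cite{OC}, and certain isolated degenerate fixed points were treated in \cite{AL}, using the sector decomposition of \cite{DRR}. We must allow arbitrary fixed points, including singular points of curves of fixed points. The reason is that $g$ is produced by H\"older's theorem on free actions on the circle, which gives no control on its fixed points.

We do not prove ergodicity when the exponents vanish, and we do not address the questions of \cite{KN} on robust transitivity and minimality. Our results suggest the following.

\begin{question}
Let $\Gamma\subset\diff$ be finitely generated and not virtually abelian.
\begin{enumerate}
\item Is $\Gamma$ ergodic whenever it preserves no net?
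\item Does $\Gamma$ preserve only finitely many nets?
\end{enumerate}
\end{question}

The article is organized as follows. In \S\ref{sec:prime} we recall prime ends and prove three topological lemmas about fixed prime ends. In \S\ref{sec:local} we show that an analytic area-preserving map behaves, near a fixed point, like a center or like a saddle with finitely many branches. These two sections are combined in \S\ref{sec:boundary} to prove Theorem \ref{th:boundary}, and Theorem \ref{th:main} is deduced in \S\ref{sec:proof}. Theorem \ref{th:ergodic} is proved in \S\ref{sec:ergodic} and Corollary \ref{cor:generic} in \S\ref{sec:generic}.

\section{Residual domains and prime ends}\label{sec:prime}

A \emph{residual domain} $V$ is a component of the complement of a continuum with more than one point. The set $K=S\sm V$ is again such a continuum. A \emph{ray} is a path $\rho\colon[0,1)\to V$ that leaves every compact subset of $V$. A \emph{crosscut} is an open arc in $V$ whose two ends converge to points of $K$. We use the following standard facts; see \cite{mather-area,mather-top}, or \cite[Chapter 2]{pommerenke} applied in a collar of each end of $V$.

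\begin{itemize}
\item[(P1)] $V$ is the interior of a compact surface $\wh V$, whose boundary points are the \emph{prime ends}. Homeomorphisms of $S$ that preserve $V$ extend to $\wh V$.
\item[(P2)] A ray that converges in $S$ converges in $\wh V$.
\item[(P3)] A crosscut $\sigma$ of small diameter cuts off a disk $D(\sigma)$ from $V$. The area of $D(\sigma)$ and its diameter in $\wh V$ tend to $0$ with $\diam\sigma$.
\item[(P4)] Each prime end $\xi$ has a \emph{principal set} $\Pi(\xi)\subset\partial V$, which is compact, connected and nonempty. Every ray converging to $\xi$ accumulates in $S$ on all of $\Pi(\xi)$, and some such ray has no other accumulation point. Each point of $\Pi(\xi)$ is a limit of crosscuts $\sigma_n$ such that the closures of the $D(\sigma_n)$ in $\wh V$ form a basis of neighborhoods of $\xi$.
\end{itemize}
Note that the disks cut off by two disjoint small crosscuts are disjoint or nested.

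\begin{definition}
A prime end is \emph{smooth} if the inclusion $V\to S$ extends to a homeomorphism from a neighborhood of it in $\wh V$ onto one side of a regular analytic arc, the arc included. A boundary circle $C$ of $\wh V$ is \emph{piecewise analytic} if the inclusion extends to a continuous map $\pi\colon V\cup C\to S$, and all but finitely many points of $C$ are smooth. The remaining points are the \emph{corners}.
\end{definition}

In the rest of this section, $g$ is an area- and orientation-preserving homeomorphism with $g(V)=V$, and $\xi$ is a prime end fixed by $g$. The first lemma goes back to \cite{CL}.

\begin{lemma}\label{lem:area}
If $\sigma$ is a small crosscut and the closure of $D(\sigma)$ is a neighborhood of $\xi$, then $g(\sigma)\cap\sigma\neq\emptyset$. In particular $\Pi(\xi)\subset\fix(g)$. Moreover, no crosscut $\sigma$ satisfies $\diam g^n(\sigma)\to0$ as $n\to+\infty$, or as $n\to-\infty$.
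\end{lemma}

\begin{proof}
For small crosscuts, $g(D(\sigma))=D(g(\sigma))$. If $\sigma$ and $g(\sigma)$ were disjoint, these two disks, which meet near $\xi$, would be strictly nested. This is impossible because they have the same area. The second claim follows from (P4). For the last one, the area of $D(g^n(\sigma))$ would be eventually constant, contrary to (P3).
\end{proof}

A \emph{wall} based at a fixed point $p$ is a compact arc $\tau$ with one endpoint at $p$, such that $\tau\sm\{p\}$ is disjoint from its image.

\begin{lemma}\label{lem:walls}
Let $T$ be a finite union of walls, based at points of $\Pi(\xi)$ and meeting each other only at base points. Then either $T$ contains a ray that converges to $\xi$, or there is a ray disjoint from $T$ that converges to $\xi$ and whose accumulation set in $S$ is $\Pi(\xi)$.
\end{lemma}

\begin{proof}
Assume that the first case does not occur, and let $\rho$ be a ray converging to $\xi$ with accumulation set $\Pi(\xi)$. The components of $T\cap V$ form a locally finite family of arcs in $V$, and $\rho$ eventually avoids any given one. Indeed, $\Pi(\xi)$ meets $T$ only at base points, and a component that ends at a base point converges there to a prime end other than $\xi$. So, discarding an initial part of $\rho$, we may assume that it only meets components that are small crosscuts. Let $\mc S$ be the family of components that are small crosscuts. Their diameters tend to $0$.

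If $\sigma\in\mc S$, then $\xi$ is not in the closure of $D(\sigma)$. It is not an endpoint of $\sigma$ by our assumption, and it is not between the endpoints by Lemma \ref{lem:area}. By (P3), each $D(\sigma)$ is contained in a maximal one. The closures in $V$ of the maximal disks are pairwise disjoint and locally finite, and $\rho$ eventually leaves each of them. Start $\rho$ outside all of them. Each time it is about to enter a maximal disk $D(\sigma)$, replace the part of $\rho$ up to its last exit from that disk by a path running along $\sigma$, just outside the disk. The new ray avoids $T$. The diameters of the detours tend to $0$ both in $S$ and in $\wh V$, so it has the required properties.
\end{proof}

The next lemma says that orbits in $K$ cannot cross a ray converging to $\xi$. Suppose that $\Pi(\xi)=\{p\}$, and take a chart centered at $p$. Any ray that converges to $p$ in $S$ and to $\xi$ in $\wh V$ contains a simple one. So, given a small round disk $N$ about $p$, we may take such a ray $\rho$ to be an arc that starts on $\partial N$ and otherwise lies in the interior of $N$. Let $\theta$ be a continuous branch of the argument on $N\sm\ol\rho$. It defines a section $s$, over this set, of the universal cover of the punctured chart.

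\begin{lemma}\label{lem:lift}
There is a lift $\tilde g$ of $g$ such that $\tilde g(s(z))=s(g(z))$ for all $z\in K\sm\{p\}$ close to $p$.
\end{lemma}

\begin{proof}
Let $N_1\supset N\cup g(N)$ be a small disk that does not contain $K$. The crosscuts $\sigma_n\to p$ of (P4) meet both $\rho$ and $g(\rho)$ for large $n$. Using one of them, we find a path $\beta$ in $V\cap N_1$ from the initial point of $g(\rho)$ to that of $\rho$. Consider the loop that follows $\rho$ to $p$, then $g(\rho)$ backwards, then $\beta$. Its winding number about $z\in K\cap N_1\sm\{p\}$ does not change if we shortcut it along $\sigma_n$, with $n$ large. The shortened loop lies in $V\cap N_1$, while $K$ is connected and leaves $N_1$. Thus the winding number is $0$.

For a path $c$, let $a_c(z)$ be the change of $\arg(w-z)$ as $w$ runs along $c$. We have shown that $a_\rho-a_{g(\rho)}+a_\beta=0$ on $K\sm\{p\}$ near $p$. The function $a_\beta$ is continuous near $p$. Up to a constant, $\theta-a_\rho$ is a branch of $\arg(\rho(0)-z)$, so it extends continuously to the interior of $N$. The same holds for $\theta'-a_{g(\rho)}$, where $\theta'$ is a branch of the argument on $g(N\sm\ol\rho)$. Therefore $\theta-\theta'$ agrees on $K\sm\{p\}$ with a function that is continuous at $p$. It takes values in $2\pi\Z$, so it is constant on $K\sm\{p\}$ near $p$. Since $\theta'\circ g$ is the argument of $\tilde g\circ s$ for some lift $\tilde g$, the lemma follows.
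\end{proof}

\section{Fixed points of analytic area-preserving maps}\label{sec:local}

In this section $g\in\diff$ and $g\neq\id$. We use freely that, near any of its points, a real-analytic curve in the plane consists of an even number of half-branches, each given by a convergent Puiseux series. In particular, $\fix(g)$ is a finite graph with analytic edges, possibly with isolated vertices.

\begin{lemma}\label{lem:shear}
Each edge of $\fix(g)$ has a dense set of points $q$ with the following property. There are coordinates $(x,y)$ near $q$ in which the edge is $\{y=0\}$ and the first coordinate of $g(x,y)$ is $x+y^jA(x,y)$, with $j\geq1$ and $A(q)\neq0$. In particular, both halves of a short vertical segment through $q$ are walls.
\end{lemma}

\begin{proof}
In analytic Darboux coordinates that straighten the edge, write $g(x,y)=(x+y^jA,\,y+y^jB)$ with $j$ maximal. Then $1=\det Dg=1+jy^{j-1}B+O(y^j)$. So $B(x,0)\equiv0$, and hence $A(x,0)\not\equiv0$.
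\end{proof}

\begin{definition}
A fixed point $p$ is a \emph{center} if, in some chart, the following conditions hold:
\begin{itemize}
\item[(C1)] some analytic half-branch at $p$ is a wall;
\item[(C2)] for every lift $\tilde g$ to the universal cover of the punctured chart and every neighborhood $N$ of $p$, each $z\neq p$ close enough to $p$ has a piece of orbit in $N$ along which the argument of the $\tilde g$-orbit varies by more than $6\pi$.
\end{itemize}
It is a \emph{saddle} if there are a round disk $\Delta$ about $p$ and finitely many (at least two) arcs from $p$ to $\partial\Delta$, called \emph{branches}, with the following properties. Away from $p$, the branches are disjoint regular analytic arcs, and each meets each concentric circle once. Each branch is pointwise fixed, or it is mapped into itself and contracted to $p$ by $g$ (\emph{stable}) or by $g^{-1}$ (\emph{unstable}). Moreover:
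\begin{itemize}
\item[(S1)] every half-orbit contained in $\Delta$ lies on a branch;
\item[(S2)] let $\Sigma$ be the open \emph{sector} between consecutive branches $W$ and $W'$, and $\Delta'$ a smaller disk about $p$. Let $x\in W\sm\{p\}$ and $x'\in W'\sm\{p\}$ be close enough to $p$, and let $O$ and $O'$ be neighborhoods of the arcs $[x,g(x)]\subset W$ and $[x',g(x')]\subset W'$. Then each $z\in\Sigma$ close enough to $p$ lies on a piece of orbit in $\Sigma\cap\Delta'$ that meets both $O$ and $O'$.
\end{itemize}
\end{definition}

A \emph{connection} is an invariant arc that continues an unstable branch of one saddle into a stable branch of another saddle, or of the same one.

\begin{proposition}\label{pro:local}
Let $p$ be a fixed point of $g$. If $Dg(p)$ is conjugate to a nontrivial rotation, then $p$ is a center. If its eigenvalues are positive, then $p$ is a center or a saddle.
\end{proposition}

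For isolated fixed points this is close to the results of \cite{DRR}. The invariant curves of Step 2 below are the parabolic curves of holomorphic dynamics (see \cite{hakim}), which are easy to construct when area is preserved.

\begin{proof}
Take analytic Darboux coordinates with $p=0$. Every isolated fixed point satisfies (C1). Indeed, each small circle about $0$ meets its image, so the analytic set $\{\abs{g(z)}=\abs z\}$ contains a half-branch. Along it $\abs z$ is strictly monotone, so it is a wall. For a nontrivial rotation, (C2) is clear. A hyperbolic point with positive eigenvalues is a saddle, by the stable manifold and Hartman--Grobman theorems.

It remains to consider the case where $Dg(0)$ is unipotent. Put $v=g-\id$ and $\epsilon=10^{-3}$. After a linear symplectic change of coordinates, $\norm{Dv}\leq\epsilon$ on a complex ball about $0$. We shrink neighborhoods of $0$ without further mention, and write $\wedge$ for the determinant of two vectors.

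\smallskip
\emph{Step 1: an approximate first integral.} The differential of the $1$-form $u\mapsto v\wedge(u+\frac12Dv\,u)$ is $(\det Dg-1)\,dx\wedge dy=0$. Let $F$ be its primitive with $F(0)=0$; this is Poincar\'e's generating function. The norm of $\nabla F$ is $\abs v$ up to a factor $1\pm\epsilon$, and $\norm{D^2F}\leq2\epsilon$. In particular, $\fix(g)$ is the critical set of $F$, so it is contained in $\{F=0\}$. With $v=v(z)$ and $L=Dv(z)$, we have
\[
dF_{z+tv}(v)=(v+tLv)\wedge(v+\tfrac12Lv)+O(\abs v^3)=(\tfrac12-t)\,v\wedge Lv+O(\abs v^3).
\]
Integrating over $t\in[0,1]$ gives, for real or complex $z$,
\begin{equation}\label{eq:cubic}
F(g(z))-F(z)=O(\abs{v(z)}^3).
\end{equation}
Each half-branch of $\{F=0\}$ is either pointwise fixed, or has no fixed point besides $0$. In the second case we call it \emph{simple}.

\smallskip
\emph{Step 2: an invariant curve near each simple half-branch.} After a rotation, the half-branch is $y=b(x)$, $x>0$, with $b'(0)=0$. If $u$ is tangent to it, then $v$ is parallel to $u+\frac12Dv\,u$. Thus along the half-branch $v=(v_1,v_2)$ is almost horizontal, and $v_1=-cx^k(1+o(1))$ for some $c\neq0$ and some rational $k\geq1$. If $k=1$, the same parallelism would make $(1,0)$ an eigenvector of $Dv(0)$ with a nonzero eigenvalue. So $k>1$. We assume that $c>0$. The case $c<0$ is treated in the same way using $g^{-1}$, whose displacement is $-v+O(\epsilon\abs v)$ and which also satisfies \eqref{eq:cubic}.

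On the Riemann surface of $\log x$, let $w=x^{1-k}/((k-1)c)$ and $P=\{\re w>R\}$, with $R$ large. Consider the \emph{horn}
\[
H=\{(x,y):x\in P,\ \abs{y-b(x)}<10c\abs x^k\}.
\]
In $H$, the vector $v$ is $(-cx^k,0)$ and the derivative $F_y$ is $-cx^k$, both up to an error smaller than $c\abs x^k/20$. So for $\abs h<5c^2\abs x^{2k}$ the equation $F(x,y)=h$ has a unique solution $y=Y(x,h)$ in $H$, and $Y$ is holomorphic.

Let $\mc C$ be the set of holomorphic functions $\psi$ on $P$ that are real for real $x$ and satisfy $\abs\psi\leq\abs x^{2k+1/2}$. For $\psi\in\mc C$ and $z=(x,Y(x,\psi(x)))$, let $\phi_\psi(x)$ be the first coordinate of $g(z)$, and let $e_\psi(x)=F(g(z))-F(z)$. In the coordinate $w$, the map $\phi_\psi$ differs from $w\mapsto w+1$ by less than $1/10$. Hence it maps $P$ into $P$, and $\abs{w(\phi_\psi^n(x))}\geq(\abs{w(x)}+n)/2$. By \eqref{eq:cubic} we have $e_\psi=O(\abs x^{3k})$, and therefore
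\[
\mc T\psi:=-\sum_{n\geq0}e_\psi\circ\phi_\psi^n=O\bigl(\abs w^{1-3k/(k-1)}\bigr)=O(\abs x^{2k+1}),
\]
uniformly in $\psi$. For large $R$, the operator $\mc T$ maps $\mc C$ continuously into itself. The set $\mc C$ is convex, and compact for locally uniform convergence, so $\mc T$ has a fixed point $\psi$ by the Schauder--Tychonoff theorem. It satisfies $\psi\circ\phi_\psi=\psi+e_\psi$. This means that the graph $y=Y(x,\psi(x))$ is mapped into itself. Its real part $W$ is a regular analytic arc whose points converge to $0$. By Cauchy's estimates its slope tends to $0$, and $\psi'=O(\abs x^{2k})$ near the real axis.

Put $U=F-\psi(x)$. For small real $x$, the function $U\circ g-U$, evaluated at $(x,Y(x,h))$, is holomorphic in $\abs h<4c^2x^{2k}$. It is $O(x^{3k})$ there, and it vanishes at $h=\psi(x)$. The Schwarz lemma gives
\begin{equation}\label{eq:horn}
\abs{U\circ g-U}\leq C\abs v\abs U\quad\text{at real points of $H$ where }\abs F\leq c^2x^{2k}.
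\end{equation}

\smallskip
\emph{Step 3: a function that measures the distance to the branches.} From now on all points are real. The \emph{branches} are the fixed half-branches of $\{F=0\}$ and the curves $W$ of Step 2. Let $\chi$ be a smooth function equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Define
\[
\Phi=F-\chi\bigl(F/(c^2x^{2k})\bigr)\,\psi(x)
\]
in each horn, and $\Phi=F$ elsewhere. A horn contains no zeros of $F$ other than its own half-branch, so the supports of the corrections are disjoint. The function $\Phi$ is continuous, and it vanishes exactly at $0$ and on the branches. We claim that
\begin{equation}\label{eq:phi}
\abs{\Phi\circ g-\Phi}\leq C\abs v\abs\Phi .
\end{equation}
At points of a horn with $\abs F\leq\frac12c^2x^{2k}$, this is \eqref{eq:horn}. At all other points we have $\abs F\geq\frac14\abs v^2$. Indeed, suppose that $\abs{F(z)}<\frac14\abs{v(z)}^2$. Moving in the direction of $\pm\nabla F(z)$, we find a zero of $F$ within distance $\frac12\abs{v(z)}$, and $v\neq 0$ there. This zero lies on a simple half-branch, so $z$ is in the corresponding horn and $\abs{F(z)}\leq\frac12c^2x^{2k}$. Now at the other points $\abs\Phi\geq\frac12\abs F$. In one iterate $F$ changes by $O(\abs v^3)$. So does the correction term, since $\psi=O(x^{2k+1})$ changes by $O(x^{3k})$ and the argument of $\chi$ changes by $O(x^{k-1})$. This proves \eqref{eq:phi}.

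\smallskip
\emph{Step 4: orbits that do not turn have bounded length.} Join the consecutive points of a non-fixed piece of orbit in a small disk $\Delta$ by segments. We claim that, if the argument varies in an interval of length $\Theta$ along this polygon, then its length is bounded by a constant that depends only on $\Theta$.

Along the segment $[z,g(z)]$, the vector $v$ differs from $v(z)$ by at most $\epsilon\abs{v(z)}$. In particular the polygon avoids $\fix(g)$. Choose $\beta\in[\pi/6,\pi/3]$ such that
\[
Q(z)=\sin^2\beta\,\langle z,v\rangle^2-\cos^2\beta\,(z\wedge v)^2
\]
is not identically zero. A non-fixed half-branch of $\{Q=0\}$ is almost radial, while $v$ makes the angle $\beta$ with the radial line at its points. So the polygon can cross it in only one direction. In the universal cover of $\Delta\sm\{0\}$, each lift of such a half-branch is crossed at most once. The polygon therefore consists of a bounded number of pieces on which $Q\neq0$. Where $Q>0$, the radius is monotone and changes at a rate at least $1/3$ with respect to arclength. Where $Q<0$, the same holds for the argument, with rate at least $1/(3\abs z)$. The claim follows.

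By \eqref{eq:phi}, along such a piece of orbit $\Phi$ changes at most by a bounded factor. If $\Phi\neq0$ the piece cannot be infinite, since it would converge to a fixed point, where $\Phi=0$.

\smallskip
\emph{Step 5: conclusion.} Suppose that there are no branches. Then $0$ is an isolated fixed point and an isolated zero of $\Phi$. By Step 4, an orbit that starts close to $0$ stays close to $0$ until its argument has varied by $7\pi$, and this eventually happens. This is (C2) for the lift close to the identity, and for the other lifts (C2) is obvious. So $p$ is a center.

Otherwise there are at least two branches. The map $g$ preserves each of them near $0$, hence also each sector. Step 4 applies to orbits in a sector and gives (S1). To prove (S2), let $z\in\Sigma$ tend to $0$. Its orbit leaves $\Delta'$ in the future and in the past. Until then $\Phi$ tends uniformly to $0$ along the orbit, which therefore stays arbitrarily close to $W\cup W'$. Fix a disk $\Delta''$ about $0$ that misses the two arcs in (S2). On its last trip from $\Delta''$ to $\partial\Delta'$, the forward orbit follows one of the two branches, and the same is true of the backward orbit.

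They cannot follow the same branch. Indeed, near a stable branch points move inwards, and near an unstable one they move outwards. Near a point of a fixed branch given by Lemma \ref{lem:shear}, all points on the side of $\Sigma$ move in the same direction. So the orbit follows both $W$ and $W'$, and it meets $O$ and $O'$.
\end{proof}

\section{Fixed prime ends}\label{sec:boundary}

Let $g$, $V$ and $C$ be as in Theorem \ref{th:boundary}, let $K=S\sm V$, and let $\xi\in C$ be any fixed prime end.

\begin{lemma}\label{lem:point}
The principal set $\Pi(\xi)$ is a single point.
\end{lemma}

\begin{proof}
Otherwise, being a connected subset of $\fix(g)$, it contains an open subarc of an edge. Choose two points of this subarc as in Lemma \ref{lem:shear}, and a thin box around the piece of edge between them. We take the two transversals of that lemma as its short sides, and its long sides disjoint from $\fix(g)$. Each short side is a union of two walls. By (P4), these walls contain no ray converging to $\xi$. By Lemma \ref{lem:walls}, some ray with accumulation set $\Pi(\xi)$ avoids the short sides, and it eventually avoids the long ones. This is impossible, because $\Pi(\xi)$ has points both inside and outside the box.
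\end{proof}

Write $\Pi(\xi)=\{p\}$.

\begin{lemma}\label{lem:center}
The point $p$ is a saddle for $g^2$.
\end{lemma}

\begin{proof}
We first show that $p$ is not a center for $g$. Otherwise, let $\tau$ be the wall in (C1). There is a ray $\rho$ that converges to $p$ and to $\xi$ and avoids $\tau$. This follows from Lemma \ref{lem:walls}; if $\tau$ contains a ray converging to $\xi$, we take the image of that ray under $g$. The branch $\theta$ of the argument in Lemma \ref{lem:lift} then takes values in an interval of length less than $5\pi$. By that lemma, the same is true of the argument along $\tilde g$-orbits of points of $K$, as long as they remain near $p$. Since $p$ is not isolated in $K$, this contradicts (C2).

So $Dg(p)$ is not conjugate to a nontrivial rotation. It follows that $Dg^2(p)$ has positive eigenvalues. Also $g^2\neq\id$, because an involution is locally linearizable and $g\neq\id$. The argument above applies to $g^2$ as well, and we conclude by Proposition \ref{pro:local}.
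\end{proof}

Branches and sectors will now refer to $g^2$. We say that a branch or a sector \emph{lies in} a set if all its points close to $p$, other than $p$, belong to that set.

\begin{lemma}\label{lem:branch}
Each branch $W$ lies in $K$ or in $V$. In the second case, the two adjacent sectors lie in $V$.
\end{lemma}

\begin{proof}
Suppose that $W$ is stable or unstable. If $W\sm\{p\}$ met both $K$ and $V$, then by invariance it would contain a crosscut, whose iterates would converge to $p$. This contradicts Lemma \ref{lem:area}. If $W$ lies in $V$, we may take $O\subset V$ in (S2), so the adjacent sectors lie in $V$.

Suppose that $W$ is fixed and does not lie in $K$. Then $V$ contains points of $W$ arbitrarily close to $p$. By (S2) again, the adjacent sectors lie in $V$. If there were a point of $K\cap W$ between two points of $V\cap W$ close to $p$, the part of $K\cap W$ between them would be open and closed in $K$. Since $K$ is connected, $W$ lies in $V$.
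\end{proof}

\begin{proof}[Proof of Theorem \ref{th:boundary}]
Let $\rho$ be a ray converging to $p$ and to $\xi$. Some branch lies in $K$, since otherwise $p$ would be isolated in $K$ by Lemma \ref{lem:branch}. The branches that lie in $K$ cut a small disk about $p$ into wedges, and $\rho$ ends up in one of them, say $\mc W$. We claim that $\mc W$ lies in $V$.

If $\mc W$ contains a branch, this follows from Lemma \ref{lem:branch}. Otherwise $\mc W$ is a sector $\Sigma$, whose sides $W$ and $W'$ lie in $K$. Take $\rho$, $N$, $\theta$ and $\tilde g$ as in Lemma \ref{lem:lift}, applied to $g^2$. Let $\theta_\Sigma$ be a continuous branch of the argument on $\ol\Sigma\sm\{p\}$. The arc $\rho$ divides $\ol\Sigma\cap N\sm\{p\}$ into two parts, one containing $W$ and the other $W'$. The function $\theta-\theta_\Sigma$ is constant on each part, and the two constants differ by $2\pi$. Applying Lemma \ref{lem:lift} to the points of $W$, we see that $\tilde g$ preserves each lift of $\Sigma$. Consequently $\theta-\theta_\Sigma$ is constant along orbits in $K\cap\Sigma$, as long as they remain in some disk $\Delta'$ about $p$. But by (S2), the orbit of any point of $\Sigma$ close enough to $p$ visits both parts without leaving $\Delta'$. So these points are not in $K$, which proves the claim.

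Thus the part of $\mc W$ in a small disk is a subset of $V$, bounded by a crosscut and by two branches contained in $K$ (or by the two sides of one branch). Its closure in $\wh V$ is a neighborhood of $\xi$. The inclusion into $S$ extends continuously to this neighborhood, and all its prime ends other than $\xi$ are smooth.

This holds for every fixed prime end of $C$. Any other point of $C$ converges under iteration to a fixed one, so it is smooth. The set of non-smooth points is therefore closed and discrete, hence finite. Finally, on each side of a fixed prime end, $\pi(C)$ follows a fixed, stable or unstable branch. So the fixed set of $g^2$ in $C$ is a finite union of points and intervals (or all of $C$), and each complementary interval is mapped onto a connection.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We begin with a more precise statement about invariant domains.

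\begin{theorem}\label{th:domain}
Let $\Gamma\subset\diff$ be a non-abelian group that preserves a residual domain $V$ and a boundary circle $C$ of $\wh V$. Then $C$ is piecewise analytic.
\end{theorem}

\begin{proof}
The group $\Gamma$ acts on $C$ by orientation-preserving homeomorphisms. By H\"older's theorem, a group that acts freely on the circle is abelian (see \cite{ghys}). So some $g\neq\id$ in $\Gamma$ has a fixed point in $C$, and Theorem \ref{th:boundary} applies.
\end{proof}

For instance, two elements of $\diff$ that preserve a frontier in the sense of \cite{KN}, and each of its sides, must commute unless the frontier is a piecewise analytic curve.

\begin{proof}[Proof of Theorem \ref{th:main}]
We use repeatedly that, if a subgroup of $\Gamma$ permutes a family of disjoint nonempty open sets, then each of them has a finite orbit. This holds because area is preserved and finite.

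If (2) holds, the stabilizer of a component of the complement of the net has finite index and is not transitive. So (1) fails.

Suppose that (1) fails. By Baire's theorem, some subgroup of finite index preserves a nonempty open set $U$ that is not dense. Let $U_0$ be a component of $U$, and $V$ a component of $S\sm\ol{U_0}$. Then $V$ is a residual domain with a finite $\Gamma$-orbit. The elements of $\Gamma$ that preserve $V$ and each boundary circle of $\wh V$ form a subgroup of finite index, which is not abelian. By Theorem \ref{th:domain}, all these circles are piecewise analytic. Hence
\begin{equation}\label{eq:net}
\mc N=\bigcup_{\gamma\in\Gamma}\partial(\gamma V)
\end{equation}
is an invariant net. It is nowhere dense and contains $\partial V$, which separates $V$ from $U_0$. So it disconnects $S$.

The images of the corners form a finite invariant set. If $\Gamma$ has no finite orbit there are no corners, and $\mc N$ is a finite union of immersed analytic circles. Its singular points again form a finite invariant set, so there are none, and $\mc N$ is a disjoint union of analytic circles.
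\end{proof}

\begin{remark}
The same proof gives an explicit criterion in class $C^1$. By \cite{OC}, if all fixed points of an area-preserving map are hyperbolic or elliptic, a fixed prime end forces a saddle connection. So a group of $C^1$ area-preserving diffeomorphisms that is not virtually abelian is transitive, provided that no nontrivial element has a saddle connection or a fixed point with eigenvalue $1$.
\end{remark}

\section{Ergodicity}\label{sec:ergodic}

Theorem \ref{th:ergodic} follows from Theorem \ref{th:main} and the next proposition. For a single diffeomorphism, the proposition is due to F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, Tahzibi and Ures \cite{RRTU}, and we follow their idea of trapping one component in small rectangles of another. We write $m$ for the area.

\begin{proposition}\label{pro:hyperbolic}
Let $\mu$ be a finitely supported probability measure on the $C^2$ area-preserving diffeomorphisms of $S$, whose support generates a transitive group $\Gamma$. Then $\{\lambda>0\}$ does not contain two disjoint $\Gamma$-invariant sets of positive area.
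\end{proposition}

\begin{proof}
Suppose that $A$ and $A'$ are two such Borel sets, and fix a $\mu^{\Z}$-typical sequence of maps. By the random ergodic theorem, the forward empirical measures of almost every point converge to its ergodic component. Let $A^s$ be the set of all points whose forward empirical measures converge to a measure that gives full mass to $A$. Then $A^s$ is saturated by stable manifolds, and it coincides with $A$ up to a null set. Define $A^u$ using the past, and likewise $A'^s$ and $A'^u$.

We use the stable manifold and absolute continuity theorems for random diffeomorphisms \cite[Chapter III]{LQ}, in both time directions. They provide a compact set $\Lambda\subset A^s\cap A^u$ of positive area, inside a coordinate rectangle, with the following properties. Each $x\in\Lambda$ lies on an almost vertical stable curve $W^s(x)$ and on an almost horizontal unstable curve $W^u(x)$. These curves are $C^1$ and cross the rectangle. Distinct curves of the same kind are disjoint. The holonomies along each family, between transverse coordinate segments, are absolutely continuous with bounded Jacobian. By Fubini's theorem, for $W=W^s$ or $W^u$ and every disk $B$,
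\[
m\{x\in\Lambda:W(x)\cap B\neq\emptyset\}\leq C\diam B.
\]
This has two consequences. First, a set of zero length is missed by $W(x)$ for almost every $x\in\Lambda$. Second, by Fubini's theorem again, a set of zero area meets $W(x)$ in zero length for almost every $x\in\Lambda$. Choose $\Lambda'$ for $A'$ in the same way.

Let $\gamma\in\Gamma$ and $i,j\in\{s,u\}$. The set $A^i\cap\gamma^{-1}(A'^j)$ has zero area. So for almost every $x\in\Lambda$, the set $\gamma(W^i(x))\cap A'^j$ has zero length. For almost every $x'\in\Lambda'$, the curve $W^j(x')\subset A'^j$ misses this set. Hence $\gamma(W^i(x))\cap W^j(x')=\emptyset$ for almost every pair $(x,x')$.

Now pick infinite sequences of points of $\Lambda$ and of $\Lambda'$ independently at random. Let $G$ and $G'$ be the unions of their stable and unstable curves. Almost surely, $G$ is disjoint from $\gamma(G')$ for all $\gamma\in\Gamma$. Moreover, each of $G$ and $G'$ is a connected grid that bounds open curvilinear rectangles of arbitrarily small area. Choose rectangles $R$ of $G$, $R'$ of $G'$ and $R''$ of $G$ such that
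\[
m(R'')<m(R')<\min\{m(R),m(S\sm R)\}.
\]
By transitivity, some $\gamma(R')$ meets $R''$. It is too large to be contained in $R''$, so it meets $G$. As $G$ is connected and avoids $\gamma(\partial R')$, we get $\partial R\subset G\subset\gamma(R')$. But then the disk $\gamma(R')$ contains one of the two components of $S\sm\partial R$, which is impossible by the choice of areas.
\end{proof}

\section{Generic analytic pairs}\label{sec:generic}

The last step of the following proof is a version of Moeckel's dimension count \cite{moeckel}. Theorem \ref{th:main} allows us to carry it out with analytic perturbations.

\begin{proof}[Proof of Corollary \ref{cor:generic}]
For open sets $U$ and $U'$, the existence of a word that maps a point of $U$ into $U'$ is a $C^0$-open condition. This gives the $G_\delta$ property.

Embed $S$ analytically in a Euclidean space. Polynomials are $C^2$-dense among functions on $S$, and their Hamiltonian vector fields extend to a common complex neighborhood. We will list countably many $C^0$-open conditions on $g$ that together imply transitivity. We will also show that each of them can be achieved by composing any $g$ with finitely many polynomial Hamiltonian flows, for arbitrarily short times. Imposing the conditions one after another, with times that decrease fast enough, then proves the corollary.

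The first conditions are $f^ng^n\neq g^nf^n$, for $n\geq1$. They ensure that $\gen{f,g}$ is not virtually abelian. Suppose that $f^n$ commutes with $(hg)^n$ whenever $h$ is a composition of such flows for short times. By analyticity in the times, this holds for all $h$ in the group generated by the flows. That group is transitive on $k$-tuples of distinct points for every $k$, since its orbits on the connected space of such tuples are open. Take $x$ with $f^n(x)\neq x$. We can choose $h$ so that $hg$ fixes $x$ while $(hg)^n$ moves $f^n(x)$, a contradiction.

It remains to exclude the nets \eqref{eq:net}. Such a net is made of curves $\pi(C)$, where $C$ is a piecewise analytic boundary circle preserved by a power of $f$. If the rotation number on $C$ is rational, then by Theorem \ref{th:boundary} the curve $\pi(C)$ consists of fixed arcs and connections of a power of $f$. By (S1), the saddles of a given power that have non-fixed branches form a discrete set. So all these curves lie in a countable union of analytic arcs that depends only on $f$. If the rotation number is irrational, $C$ has no corners, $\pi$ is finite-to-one, and $\pi(C)$ has no periodic points. The singular points and the isolated intersections of such curves would be periodic. So these curves are embedded circles, and any two are disjoint or equal.

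Using a countable basis of rectangles in Darboux charts, we obtain countably many compact families $\mc K$ with the following properties. Each $\mc K$ is a totally ordered family of $1$-Lipschitz graphs across one rectangle, and every arc of the curves above contains a member of one of the families. Two ordered $1$-Lipschitz graphs at distance $\delta$ enclose an area at least $c\delta^2$. Thus each $\mc K$ can be covered by $O(\delta^{-2})$ sets of diameter $\delta$.

For each pair of families $\mc K,\mc K'$, we impose the condition that no $J\in\mc K$ and $J'\in\mc K'$ satisfy $J'\subset g(J)$. These conditions are $C^0$-open, and together they exclude invariant nets of the form \eqref{eq:net}. To achieve one of them, let $(x,y)$ be the coordinates on the rectangle of $\mc K'$. Let $H_1,\dots,H_5$ be polynomials that are $C^2$-close to $x,\dots,x^5$ there, and let $\varphi_t$ be the time-one map of $\sum t_iH_i$, for small $t\in\R^5$. Call $t$ \emph{bad} if $J'_t\subset\varphi_tg(J_t)$ for some $J_t\in\mc K$ and $J'_t\in\mc K'$.

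Suppose that $s$ and $t$ are bad, that $J_s$ is $\delta$-close to $J_t$, and that $J'_s$ is $\delta$-close to $J'_t$. Let $z$ lie in the middle half of $J'_t$. Then $\varphi_s\varphi_t^{-1}(z)$ is within $O(\delta)$ of $\varphi_sg(J_s)$. This is a uniformly bi-Lipschitz arc containing $J'_s$, so it coincides with $J'_s$ in a neighborhood of $z$ of uniform size. Hence $\varphi_s\varphi_t^{-1}(z)$ is within $O(\delta)$ of $J'_t$. On the other hand, up to a small multiple of $\abs{s-t}$, the displacement of $z$ is vertical and has size $\abs{\sum i(s_i-t_i)x^{i-1}}$. For a suitable $z$ this is at least $c\abs{s-t}$. Therefore $\abs{s-t}=O(\delta)$. It follows that the bad parameters can be covered by $O(\delta^{-4})$ balls of radius $O(\delta)$. They have measure zero in $\R^5$, so there are arbitrarily small parameters that are not bad.
\end{proof}

\end{document}
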